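\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\V}{\mathbb V}\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathbb H}\newcommand{\co}{\mathcal O}
\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}\newcommand{\fl}{\mathfrak l}
\newcommand{\fP}{\mathfrak P}\newcommand{\fQ}{\mathfrak Q}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Cl}{\mathrm{Cl}}\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erf}{erf}\DeclareMathOperator{\diag}{diag}
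\DeclareMathOperator{\cores}{cor}\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title{Algebraicity of singular moduli for a real quadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a real quadratic field, and let $p$ be an odd prime inert in $K$. Darmon and Vonk attach an infinite $p$-adic product to a pair of real quadratic points, and conjecture that it is algebraic once the weight two cusp forms of level $p$ have been removed by a Hecke operator. We prove this for pairs of points of $K$, together with a Shimura reciprocity law and a bound on the prime factors.

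The theorem concerns the product itself, and not only its norm to $\Q_p$. The main step is the construction of a $p$-adic analogue of a harmonic Maass form of weight one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a real quadratic field with conjugation $x\mapsto x'$, and let $p$ be an odd prime inert in $K$. The irrational elements of $K$ then lie on Drinfeld's $p$-adic upper half plane. To two real quadratic points of that half plane, Darmon and Vonk \cite{DV1,DV2} attach a $p$-adic number. On the strength of extensive computations they conjecture that it is algebraic, and that it behaves like the differences of singular moduli studied by Gross and Zagier \cite{GZ}.

We prove the algebraicity when both points lie in $K$. In this case the conjecture produces elements of ring class fields of $K$ from data attached to $K$ alone.

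\subsection{Statement of the results}

Put $\Gamma=\SL_2(\Z)$. By an \emph{RM point} we mean a $\tau\in K$ with $\tau>\tau'$ such that the multiplier ring of $\fa_\tau=\Z\tau+\Z$ has discriminant $D_\tau$ prime to $p$. Every irrational element of $K$ is equivalent to such a point under $\GL_2^+(\Z[1/p])$. Let $H_\tau$ be the narrow ring class field of discriminant $D_\tau$. The stabilizer of $\tau$ in $\Gamma$ is $\Gamma_\tau=\pm\gamma_\tau^\Z$, where $\gamma_\tau$ translates the geodesic $\{\tau',\tau\}$ of the complex upper half plane $\HH$ toward $\tau$.

Fix RM points $\omega$ and $\tau$, and let $M(m)$ be the set of integer matrices of determinant $m\ge1$. Call $m$ \emph{regular} if $\tau\notin M(m)\omega$. For $r_1,r_2\in\mathbb P^1(\Q)$ set
\[
F_m\{r_1,r_2\}(X)=\prod_{\beta\in M(m)/\Gamma_\omega}(X-\beta\omega)^{\{\beta\omega',\beta\omega\}\cdot\{r_1,r_2\}} .
\]
The exponents are oriented intersection numbers, and almost all vanish. The map $\gamma\mapsto F_m\{\infty,\gamma\infty\}$ is a cocycle on $\Gamma$ modulo scalars. It lifts to a true cocycle, uniquely up to twelfth roots of unity. For regular $m$, let $P_m(\omega,\tau)$ be the result of evaluating the lift at $\gamma_\tau$, and then at $X=\tau$. The integers $mp^{2n}$ are again regular, and the \emph{real quadratic singular modulus} is
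\begin{equation}\label{J def}
J_m(\omega,\tau)=\lim_{n\to\infty}P_{mp^{2n}}(\omega,\tau)\in\C_p^\times/\mu_{12}.
\end{equation}
This is the value at $\tau$ of the theta cocycle of \cite{DV2} attached to the $m$-th Hecke translate of $\omega$. We recall its convergence in \S\ref{ss:coordinates}.

\begin{bigtheorem}\label{A}
Let $n_1,\dots,n_{m_0}$ be integers, with $n_m=0$ unless $m$ is regular. Assume that $\sum_m n_ma_m(f)=0$ for every cusp form $f=\sum a_m(f)q^m$ in $S_2(\Gamma_0(p))$. Then
\[
J(\omega,\tau)=\prod_mJ_m(\omega,\tau)^{n_m}
\]
is algebraic, and a positive power of it lies in $H_\omega H_\tau$.
\end{bigtheorem}

For a finite idele $t$ of $K$, let $t\tau$ be an RM point whose lattice is a totally positive multiple of $t\fa_\tau$. It is unique up to $\Gamma$. Let $\co$ be the ring of integers of $K$.

\begin{bigtheorem}\label{B}
Keep the hypotheses of Theorem \ref{A}.
\begin{enumerate}[(a)]
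\item In $\Q\otimes\big((H_\omega H_\tau)^\times/\co[1/p]^\times\big)$ we have
\[
J(t\omega,t\tau)=\rec(t)^{-1}J(\omega,\tau).
\]
\item If $J(\omega,\tau)$ has nonzero valuation at a prime above $\ell\ne p$, then $\ell$ does not split in $K$, and $\ell\le m_0\sqrt{D_\omega D_\tau}$.
\end{enumerate}
\end{bigtheorem}

The primes emphasized in \cite{DV1} are those for which $X_0(p)/w_p$ has genus zero. For them the result takes a simple form.

\begin{bigtheorem}\label{C}
Suppose $\tau\notin\Gamma\omega$. If $p\in\{3,5,7,13\}$, then $J_1(\omega,\tau)$ is algebraic. If $p\in\{11,17,19,23,29,31,41,47,59,71\}$, then $J_1(\omega,\tau)/J_p(\omega,\tau)$ is algebraic.
\end{bigtheorem}

\begin{remark}
We do not determine the power in Theorem \ref{A}, or the exponents in the factorization predicted by \cite[Conjecture 3.27]{DV1}. Nor do we treat $p=2$, ramified $p$, points from two different fields, or divisors that are principal for a reason other than a Hecke relation.
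\end{remark}

The closest earlier results are these. Darmon, Pozzi, and Vonk \cite{DPV} proved algebraicity for the Dedekind--Rademacher cocycle, which has no zeros or poles. Daas \cite{Daas} adapted their method to norms of the analogous products at CM points. Sprehe \cite{Sprehe} proved the antisymmetry of real quadratic singular moduli by viewing them, as in \cite{DGL}, as functions of two variables. We use that point of view in \S\ref{s:intersection}.

The plan of multiplying one of Hecke's indefinite theta series by the derivative of a $p$-adic family through another is due to Darmon and Vonk, in announced work \cite{DV3} that we have not been able to consult. The first order Galois deformations of such series were computed by Bella\"iche--Dimitrov \cite{BD} and Darmon--Lauder--Rotger \cite{DLR}.

\subsection{The value and its norm}

The logarithm of (\ref{J def}) is governed by a theta series in which $q^{xx'}$ is weighted by $\log x$. The derivative of a Hida family supplies only the weight $\log(xx')$, and so sees only the norm of $J_m$ to $\Q_p$. To obtain $\log x$ one needs a character of the Galois group of $K$ that restricts to the logarithm on the local units at $p$. The fundamental unit forbids this.

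Such a character does exist modulo $p^N$ if it may ramify at an auxiliary prime. We combine it with the class of \cite{DLR} to obtain an ordinary Galois representation modulo $p^N$, which is modular by the theorem of Wiles. The contribution of the auxiliary prime turns out to be a mock modular form independent of that prime, so we may let $N\to\infty$. The result, Theorem \ref{weight one}, is a $p$-adic counterpart of the harmonic Maass forms of Charollois and Li \cite{CL}.

Auxiliary primes of this kind go back to \cite{TW}. They are applied to dihedral forms in \cite{DHRV}, and Dasgupta and Kakde \cite{DK} use auxiliary primes to remove a similar norm from the Gross--Stark formula.

\subsection{Notation}

Let $d_K$ be the discriminant of $K$, and $\epsilon_K$ its fundamental unit. Fix embeddings $K\subset\R$ and $\overline K\subset\C_p$, and let $\fP$ be the resulting prime above $p$. The symbol $\log$ always denotes the $p$-adic logarithm with $\log p=0$. The reciprocity map $\rec$ sends uniformizers to arithmetic Frobenius elements.

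We view complex numbers as $p$-adic through an isomorphism $\iota:\C\to\C_p$, which need not be compatible with these embeddings. Integrality and congruences refer to $\iota$. Put
\[
\cU=\C\otimes_\Z(K^{\mathrm{ab}})^\times,\qquad\log_\iota=\iota\otimes\log:\cU\to\C_p .
\]
Galois groups act on the second factor of $\cU$. At the very end we will vary $\iota$.

Our $q$-series have exponents $r\in\Z_{(p)}$, and $a_r$ denotes the coefficient of $q^r$. The operator $V_d$ replaces $q$ by $q^d$, and $a_r(U_pg)=a_{pr}(g)$. We write $g^{[j]}$ for the sum of the terms of $g$ with $\ord_p(r)=j$, and put $\ord(g)=\sum_jj\,g^{[j]}$. Finally, $\cK=\prod_{v\ne p}\SL_2(\Z_v)$, with principal congruence subgroups $\cK(M)$.

\section{Indefinite theta series}

Fix a positive rational number $\alpha$ that is a $p$-adic unit, and equip $K$ with the quadratic form $Q(x)=\alpha xx'$.

\subsection{Completions}

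Let $\cS$ be the space of complex Schwartz functions on the finite adeles of $K$ away from $p$. We regard $\phi\in\cS$ as a function on $K$ by tensoring it with the characteristic function of $\co_p$. The Weil representation is a smooth right action $\phi\mapsto\phi|\gamma$ of $\cK$ on $\cS$. It preserves integral functions. For an idele $\eta$ of norm one, it commutes with $\phi\mapsto\phi^\eta$, where $\phi^\eta(x)=\phi(\eta x)$.

For $z\in\HH$ and $s>0$, put $q=e^{2\pi iz}$ and
\[
b_s(x)=\tfrac12\sqrt\alpha\,(x/s-sx'),\qquad E_s(x)=\erf\big(2\sqrt{\pi\im z}\;b_s(x)\big).
\]
Define
\begin{align*}
\theta_{s_1,s_2}(\phi)&=\tfrac12\sum_{x\in K}\phi(x)\big(\sgn b_{s_1}(x)-\sgn b_{s_2}(x)\big)q^{Q(x)},\\
R_s(\phi)&=\tfrac12\sum_{x\in K}\phi(x)\big(E_s(x)-\sgn b_s(x)\big)q^{Q(x)}.
\end{align*}
The first makes sense as a formal series for any function $\phi$ supported on a lattice. By \cite[Chapter 2]{Zwegers}, the function $\hat\theta_{s_1,s_2}=\theta_{s_1,s_2}+R_{s_1}-R_{s_2}$ transforms in weight one by
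\begin{equation}\label{zwegers}
\hat\theta_{s_1,s_2}(\phi)|\gamma=\hat\theta_{s_1,s_2}(\phi|\gamma).
\end{equation}
For $\gamma\in\Gamma$ this remains true when $\phi$ has an arbitrary Schwartz component at $p$. If $\eta\in K$ is positive of norm one, then $R_{\eta s}(\phi)=R_s(\phi^\eta)$.

Fix a transcendental $s>0$. Given a totally positive unit $\epsilon>1$, write
\[
\theta(\phi)=\theta_{s,\epsilon s}(\phi)=\sum_{s^2<x/x'<\epsilon^2s^2}\sgn(x)\phi(x)q^{Q(x)}.
\]
If $\phi^\epsilon=\phi$, this is Hecke's cusp form of weight one. Let $\mathcal T$ be the span of these cusp forms as $\phi$, $\epsilon$, and $\alpha$ vary. As $p$ is inert, only exponents of even $p$-adic valuation occur in $\mathcal T$. The formula for the action of diagonal matrices in the Weil representation gives a diagonal $\gamma_p\in\cK$ such that
\begin{equation}\label{Up}
U_p^2f=-f|\gamma_p\quad\text{for all }f\in\mathcal T.
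\end{equation}

\begin{definition}
A \emph{completion} of $\phi\in\cS$ is a real analytic modular form $\hat\mu$ of weight one and level prime to $p$ such that, for every $\gamma\in\cK$,
\[
\mu_\gamma=\hat\mu|\gamma-R_s(\phi|\gamma)
\]
is holomorphic on $\HH$ and meromorphic at $\infty$.
\end{definition}

Two completions of $\phi$ differ by a weakly holomorphic modular form.

\begin{lemma}\label{mock}
Every $\phi\in\cS$ has a completion. If $\phi$ is integral, it has one for which all $\mu_\gamma$ have integral coefficients.
\end{lemma}

\begin{proof}
We may assume that $\phi$ is integral. Adding $\hat\theta_{s,1}(\phi)$ reduces us to the same problem with $R_1$ in place of $R_s$. In the orthogonal basis $1,\sqrt{d_K}$, the series $R_1(\phi)$ is an integral combination of products $\vartheta(z)r_b(kz)$. Here $\vartheta$ is a unary theta series of weight $1/2$ and level prime to $p$, the rational number $k>0$ is a $p$-adic unit, $b\in\Z_{(p)}$, and
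\[
r_b(z)=\sum_{n\in b+\Z}\big(\erf(\sqrt{2\pi\im z}\,n)-\sgn n\big)q^{-n^2/2}.
\]
Call a series $\sum c_r(\im z)q^r$ \emph{decaying} if each $c_r$ tends to zero at infinity.

Consider the Appell--Lerch sum
\[
\frac{e^{\pi iu}}{\vartheta_{11}(v;z)}\sum_{n\in\Z}\frac{(-1)^nq^{n(n+1)/2}e^{2\pi inv}}{1-q^ne^{2\pi iu}}.
\]
By \cite[Theorem 1.11]{Zwegers} it has a real analytic modification that transforms as a Jacobi form of weight $1/2$. Specialize the modification at $u,v\in\Z_{(p)}z+\Z_{(p)}$ outside $\Z z+\Z$, and multiply by $q^{-a^2/2}$, where $u-v\in az+\R$. The resulting functions are modular of level prime to $p$, and $\Gamma$ permutes them up to roots of unity. Each is an integral Laurent series plus a decaying series. The integrality follows from the triple product formula, because $1-\zeta$ is a unit for every root of unity $\zeta\ne1$ of order prime to $p$. For $v=1/4$ and $u=(b-1/2)z+3/4$, the decaying part is $-r_b/2$.

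Define $\hat\mu$ by replacing each $r_b$ in $R_1(\phi)$ with $-2$ times this function. Every matrix in $\GL_2^+(\Z_{(p)})$ is an element of $\Gamma$ times an upper triangular matrix. Hence every $\hat\mu|\gamma$ is again an integral Laurent series plus a decaying series. Up to a power of $\im z$, the $\bar z$-derivative of $R_1(\phi)$ is a Siegel theta series, which transforms by the Weil representation. So the decaying part of $\hat\mu|\gamma$ has the same $\bar z$-derivative as the decaying series $R_1(\phi|\gamma)$, and the two are equal.
\end{proof}

\subsection{$p$-adic modular forms}

For $M\ge3$ prime to $p$, let $\V(M)$ be Katz's $\C_p$-Banach algebra of functions on the Igusa tower over the ordinary locus of the open modular curve $Y(M)$. Put $\V=\bigcup\V(M)$. We use the following standard facts \cite{Katz,Hida}.
\begin{enumerate}[(V1)]
\item The norm on $\V$ is the sup norm of the $q$-expansion, and $\cK\times\Z_p^\times$ acts by isometries. By \'etale descent, an element fixed modulo $p^N$ by $\cK(M)$ is congruent modulo $p^N$ to an element of $\V(M)$.
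\item A weakly holomorphic form on $\Gamma(M)\cap\Gamma_1(p^n)$ lies in $\V(M)$, and $\cK$ acts on it through matrices congruent to $1$ modulo $p^n$. If it has weight $k$ and character $\chi$ at $p$, then the operator $\langle c\rangle$ attached to $c\in\Z_p^\times$ multiplies it by $c^k\chi(c)$.
\item The operators $V_d$, for $0<d\in\Z_{(p)}$, and $g\mapsto g^{[j]}$ preserve $\V$. The latter commutes with $\cK$. Also $(V_p^jg)|\gamma=V_p^j(g|\gamma^{(j)})$, where $\gamma^{(j)}=\diag(p^j,1)\gamma\diag(p^{-j},1)$.
\item Say that $g$ has weight $k$ if $\langle c\rangle g=c^kg$ for all $c$. If $g$ has weight two, is fixed by $\cK$, and involves no negative powers of $q$, then $\lim U_p^{n!}g$ is a classical form of weight two on $\Gamma_0(p)$.
\end{enumerate}
Let $\fe\in\V$ be $1/k$ times the logarithm of the level one Eisenstein series of weight $k=2(p-1)$ with constant term $1$. It is fixed by $\cK$, and $\langle c\rangle\fe=\fe+\log c$.

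\begin{definition}
A \emph{system} is a locally constant map $\gamma\mapsto F_\gamma$ from $\cK$ to $q$-series over $\C_p$. It is \emph{modular} if there is a $g\in\V$ with $F_\gamma=g|\gamma$ and $\langle c\rangle g=cg$ for all $\gamma$ and $c$. It is \emph{modular modulo $p^N$} if there is a $g\in\V$ for which these equalities hold modulo $p^N$.
\end{definition}

A system that is modular modulo every $p^N$ is modular. Indeed, it factors through some $\cK/\cK(M)$. By (V1) the forms $g$ may then be taken in $\V(M)$, where they converge. We write $\sim$ for equality up to a modular system.

\subsection{The logarithmic theta series}

Suppose $\phi^\epsilon=\phi$, choose a completion of $\phi$, and define a system
\begin{equation}\label{G def}
\G(\phi)_\gamma=\theta\big((\phi|\gamma)\cdot\log\big)+\log\epsilon\cdot\mu_\gamma-\fe\,\theta(\phi|\gamma).
\end{equation}
Up to $\sim$ it is independent of the completion, and linear in $\phi$.

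\begin{lemma}\label{invariance}
Up to $\sim$, replacing $\epsilon$ by $\epsilon^n$ multiplies $\G(\phi)$ by $n$. If $\eta\in K$ has norm one, then $\G(\phi^\eta)\sim\sgn(\eta)\G(\phi)$.
\end{lemma}

\begin{proof}
The first claim follows from
\[
\theta_{s,\epsilon^ns}(\phi\log)=n\theta(\phi\log)+\tbinom n2\log\epsilon\cdot\theta(\phi).
\]
The second is clear for $\eta=-1$. For $\eta>0$ we have $\theta(\phi^\eta)=\theta(\phi)$, and a change of variables gives
\[
\theta(\phi^\eta\log)=\theta(\phi\log)+\log\epsilon\cdot\theta_{s,\eta s}(\phi)-\log\eta\cdot\theta(\phi).
\]
The same holds for each $\phi|\gamma$. Now $\hat\mu-\hat\theta_{s,\eta s}(\phi)$ is a completion of $\phi^\eta$. With this choice, $\G(\phi^\eta)_\gamma=\G(\phi)_\gamma-\log\eta\cdot\theta(\phi)|\gamma$.
\end{proof}

The next lemma is what will allow us to remove the auxiliary primes.

\begin{lemma}\label{carry}
Suppose $\Phi\in\cS$ satisfies $\Phi-\Phi^\epsilon\equiv\log\epsilon\cdot\phi\pmod{p^N}$, and let $\hat\mu$ be a completion of $\phi$. Then $\theta(\Phi|\gamma)-\log\epsilon\cdot\mu_\gamma$ is modular modulo $p^N$.
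\end{lemma}

\begin{proof}
Write $\Phi-\Phi^\epsilon=\log\epsilon\cdot\phi+p^N\phi_1$, and let $\hat\mu_1$ be an integral completion of $\phi_1$, as in Lemma \ref{mock}. Both $\hat\theta_{s,\epsilon s}(\Phi)$ and $\log\epsilon\cdot\hat\mu+p^N\hat\mu_1$ are completions of $\Phi-\Phi^\epsilon$. Their difference is weakly holomorphic, and is the required element of $\V$.
\end{proof}

\section{Deformations of dihedral representations}

Fix a finite set $\Sigma$ of primes, not containing $p$, outside of which $\alpha$ and $d_K$ are units. Let $\ff$ be a positive integer whose set of prime divisors is $\Sigma$, and let $\Cl$ be the narrow ray class group of $K$ modulo $\ff$. Denote by $\nu\in\Cl$ the class of the ideals with a totally negative generator congruent to $1$ modulo $\ff$.

Throughout this section $\Psi:\Cl\to\C^\times$ is a character with $\Psi(\nu)=-1$. Sums over $\fa$ run over the integral ideals prime to $\Sigma$. Put $\theta_\Psi=\sum\Psi(\fa)q^{\N\fa}$. Grouping the terms by ray class shows that $V_d\theta_\Psi\in\mathcal T$ for every positive rational $\Sigma$-unit $d$.

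\subsection{A cohomology class}

Let $\Psi'$ be the conjugate of $\Psi$ under $x\mapsto x'$. The character $\psi=\Psi'/\Psi$ is odd at both real places, so it cuts out a CM field $H$. We have $H_\fP=K_p$.

Let $\Fr\in G_\Q$ be a Frobenius element at $\fP$, and choose $\xi\in\C$ with $\xi^2=\Psi(p)$. The representation $\rho$ of $G_\Q$ induced from $\Psi$ has a basis $e_1,e_2$ in which
\[
\rho|_{G_K}=\begin{pmatrix}\Psi&\\&\Psi'\end{pmatrix},\qquad\rho(\Fr)=\xi\begin{pmatrix}&1\\1&\end{pmatrix}.
\]

For a prime $\fQ$ of $H$, write $\fQ^n=(\pi)$ and set
\[
u_\fQ=\frac1n\sum_{\sigma\in\mathrm{Gal}(H/K)}\psi(\sigma)^{-1}\otimes\sigma(\pi)\in\cU.
\]
The character $\psi$ does not occur in $\C\otimes\co_H^\times$, so this is independent of $n$ and $\pi$. Moreover $u_{\sigma\fQ}=\sigma u_\fQ=\psi(\sigma)u_\fQ$. The homomorphism
\[
y\mapsto\sum_\fQ\ord_\fQ(y)\log_\iota u_\fQ-\sum_\sigma\psi(\sigma)^{-1}\log\big((\sigma y)_\fP\big)
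\]
on the ideles of $H$ vanishes on $H^\times$, and transforms by $\psi$. By class field theory and inflation-restriction, it comes from a cocycle $\kappa:G_K\to E(\psi)$, where $E$ is a finite extension of $K_p$ containing $\xi$ and the values of $\Psi$. This is the class of \cite{DLR}. On $G_H$ it is unramified outside $p$, and
\begin{equation}\label{kappa}
\kappa(\mathrm{Frob}_\fQ)=\log_\iota u_\fQ,\qquad\kappa(\rec y)=\ord_p(y)\log_\iota u_\fP-\log y
\end{equation}
for $\fQ\nmid p$ and $y\in H_\fP^\times$.

Let $e_{ij}$ be the matrix units, and let $T$ be a variable with $T^2=0$. As $G_K$ acts on $e_{21}$ by $\psi$, corestriction from $G_K$ to $G_\Q$ defines a representation
\[
\rho_\kappa=\big(1-T\cores(\kappa e_{21})\big)\rho .
\]
Write $\tr\rho_\kappa=\tr\rho+T\delta$. The Euler factors of $\rho_\kappa$ away from $\Sigma$ and $p$ define a $q$-series $\theta_\Psi^{[0]}+TA_\Psi$. Put
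\begin{equation}\label{B def}
B_\Psi=\sum_{j>0\text{ odd}}\xi^jV_p^jA_\Psi-\tfrac12\log_\iota(u_\fP)\ord(\theta_\Psi).
\end{equation}

\begin{lemma}\label{delta}
The function $\delta$ vanishes on $G_K$. If $w\notin G_K$ lies in a Weil group at $v\ne p$, then $\delta(w)=\log_\iota(c\,u_\fQ)$ for a prime $\fQ\mid v$ and a $c\in\C$, both independent of $\iota$.
\end{lemma}

\begin{proof}
The cocycle defining $\rho_\kappa$ is antidiagonal, which proves the first claim. If $w\notin G_K$ then $w^2\in G_H$. Comparing lower left entries in the Cayley--Hamilton identity for $\rho_\kappa(w)$ gives $\delta(w)=-\rho(w)_{12}\,\kappa(w^2)$. Now apply (\ref{kappa}).
\end{proof}

\subsection{Auxiliary primes}

Fix $N\ge1$. Call a prime $\fl$ of $K$ \emph{auxiliary} if it lies over a split prime $\ell\equiv1\pmod{p^N}$ outside $\Sigma$, the unit $\epsilon_K$ is not a $p$-th power modulo $\fl$, and $\fl$ has a generator $\varpi\equiv1\pmod\ff$ of negative norm. In this case $\fl'$ is also auxiliary, and $\Psi(\fl')=-\Psi(\fl)$.

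There are infinitely many auxiliary primes, by the Chebotarev theorem. Indeed, the narrow ray class field modulo $\ff$ is unramified at $p$, and so is linearly disjoint from $K(\mu_{p^N})$. Their compositum is abelian over $K$, and so contains no $p$-th root of $\epsilon_K$.

For auxiliary $\fl$, the unit $\epsilon_K$ generates $(\co/\fl)^\times\otimes\Z/p^N\cong\Z/p^N$. Hence there is a homomorphism
\[
\lambda_\fl:(\co/\fl)^\times\to\co_p/p^N,\qquad\lambda_\fl(\epsilon_K)=-\log\epsilon_K.
\]
Choose a positive multiple $h$ of the class number of $K$, independent of $N$ and $\fl$, such that $h\kappa$ is integral for every $\Psi$. For a fractional ideal $\fb$ prime to $\fl$, write $\fb^h=(x)$ and set
\[
\chi_\fl(\fb)=\log x+\lambda_\fl(x)\in\co_p/p^N .
\]
This is independent of $x$. It defines an additive character of $G_K$, unramified outside $p\fl$. On $K_p^\times$ this character sends $y\in\co_p^\times$ to $-h\log y$, and sends $p$ to $\chi_\fl(p\co)$. Define representations over $(\co_E/p^N)[T]$ by
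\[
\rho^\pm=\big(1+T\cores(\chi_\fl e_{11}\mp h\kappa e_{21})\big)\rho .
\]
They are unramified outside $\Sigma\cup\{p,\ell\}$, and
\begin{equation}\label{trace}
\tr\rho^\pm=\tr\mathrm{Ind}\big(\Psi(1+T\chi_\fl)\big)\pm Th\delta .
\end{equation}

\begin{lemma}\label{ordinary}
At $p$, the representation $\rho^\pm$ has an unramified free quotient of rank one, on which $\Fr$ acts by
\[
\pm\xi\Big(1+\tfrac12T\big(\chi_\fl(p\co)-h\log_\iota u_\fP\big)\Big).
\]
\end{lemma}

\begin{proof}
On inertia at $p$ we have $\chi_\fl=h\kappa$. So there the image of $\chi_\fl e_{11}\mp h\kappa e_{21}$ lies in the line spanned by $e_1\mp e_2$. This line is stable under $\rho(\Fr)$, so the same is true of the corestriction. The matrix $\rho^\pm(\Fr)$ has residually distinct eigenvalues, and hence an eigenline lifting $e_1\mp e_2$. This eigenline contains $T(e_1\mp e_2)$. It is therefore stable under inertia, which acts trivially on the quotient.

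To first order, the quotient character is found by applying to the cocycle the functional $X\mapsto\frac12(1,\pm1)X(1,\pm1)^{\mathrm t}$, which is invariant under the decomposition group. The result is $\frac12\cores(\chi_\fl-h\kappa)$. Its value at $\Fr$ is $\frac12(\chi_\fl-h\kappa)(\Fr^2)$, and (\ref{kappa}) completes the proof.
\end{proof}

\subsection{Modularity}

We need the ordinary case of the theorem of Wiles and Taylor--Wiles \cite[Theorem 3.3]{Wiles}, \cite{TW}, with the restrictions away from $p$ removed by Diamond \cite{Diamond}. See also \cite{Bockle}.

\begin{theorem}\label{RT}
Let $\bar\rho$ be a two-dimensional representation of $G_\Q$ over the residue field of $E$, absolutely irreducible over $\Q(\mu_p)$. Assume that at $p$ it is an extension of two distinct characters, with a chosen unramified quotient, and that $\bar\rho$ with this quotient comes from an ordinary eigenform. Let $S$ be a finite set containing $p$ and the primes at which $\bar\rho$ ramifies. Let $R$ be the universal ring for deformations that are unramified outside $S$ and have an unramified quotient at $p$ lifting the chosen one.

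Then $R$ is the corresponding local factor of Hida's reduced Hecke algebra. In particular, the homomorphisms $x_f:R\to\overline\Z_p$ attached to ordinary newforms $f$ of weight at least two have kernels with zero intersection.
\end{theorem}

The reduction of $\rho$ satisfies these hypotheses, for either quotient $\pm\xi$. It is absolutely irreducible because $\psi$ takes the value $-1$. It remains so over $\Q(\mu_p)$ because it is unramified at $p$. Both quotients come from $p$-stabilizations of the weight one newform attached to $\rho$, and hence from ordinary forms of higher weight.

Take $S=\Sigma\cup\{p,\ell\}$. As $\ell\equiv1\pmod p$ and Frobenius at $\ell$ has residually distinct eigenvalues, the universal deformation is a sum $\chi_1\oplus\chi_2$ of two characters at $\ell$ \cite{TW}. Label them so that $\chi_2$ lifts the component of $\Psi$ at $\fl'$.

Suppose $f$ is a newform as in Theorem \ref{RT} at which $\chi_2$ is unramified, and let $\rho_f$ be its Galois representation. Let $f^\flat$ be the cusp form obtained from $f$ by deleting the Euler factors at $\Sigma$, and using at $p$ and $\ell$ the linear Euler factors of the unramified quotient and of $\chi_2$. At $v\in\Sigma$ the Swan conductor of $\rho_f$ equals that of $\rho$. So the $\Sigma$-parts of the levels of $f$ and $f^\flat$ are bounded independently of $f$, $N$, $\ell$, and $\iota$.

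\begin{proposition}\label{forms}
There are finite linear combinations $g^\pm=\sum c_f^\pm f^\flat$ with the following properties modulo $p^N$. Put $g_{\Psi,\fl}=\frac12(g^++g^-)$ and $\theta_{\Psi,\fl}=\sum_{\fl\nmid\fa}\Psi(\fa)q^{\N\fa}$. Then
\begin{align}
g_{\Psi,\fl}&\equiv\sum_{\fl\nmid\fa}\Psi(\fa)\chi_\fl(\fa)q^{\N\fa}+h(1-\Psi(\fl)V_\ell)B_\Psi,\label{sum}\\
\langle c\rangle g_{\Psi,\fl}&\equiv c\,(g_{\Psi,\fl}+h\log c\cdot\theta_{\Psi,\fl}),\label{weight}\\
(g^+-g^-)^{[0]}&\equiv2h(1-\Psi(\fl)V_\ell)A_\Psi.\label{difference}
\end{align}
Moreover, for every integral polynomial $P$ and every tuple $w=(w_i)$ in $G_\Q$,
\begin{equation}\label{polynomial}
\sum_f(c_f^+-c_f^-)P(\tr\rho_f(w))\equiv2h\sum_i(\partial_iP)(\tr\rho(w))\,\delta(w_i).
\end{equation}
\end{proposition}

\begin{proof}
Fix a sign. By Lemma \ref{ordinary}, the representation $\rho^\pm$ defines a homomorphism $x:R\to(\co_E/p^N)[T]$. Its kernel is open. By Theorem \ref{RT} and compactness, it contains $\bigcap_{f\in I}\ker x_f$ for a finite set $I$.

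By (\ref{trace}), the character $x\circ\chi_2$ is the component of $\Psi(1+T\chi_\fl)$ at $\fl'$, which is unramified. Twist the universal deformation by the inverse of the Dirichlet character modulo $\ell$ that agrees with $\chi_2$ on inertia. This defines an endomorphism $\pi$ of $R$ with $x\circ\pi=x$. Replacing each $x_f$ by $x_f\circ\pi$, we may therefore assume that $\chi_2$ is unramified at every $f\in I$. We may also assume that $I$ is stable under conjugation over $E$.

The image of $R$ in $\prod_{f\in I}\overline\Z_p$ is reduced, and finite free over $\co_E$. The coefficient of $T$ in $x$ is a linear functional on this image, and lifts to an $\co_E$-valued one. Write the lift as $\sum c_f^\pm x_f$. Then (\ref{polynomial}) follows from (\ref{trace}).

The form $g^\pm$ is now congruent to the coefficient of $T$ in the $q$-series with the Euler factors of $\rho^\pm$, modified at $S$ in the same way as for $f^\flat$. If $\xi_\pm$ is the eigenvalue in Lemma \ref{ordinary}, that series is
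\[
\sum_{j\ge0}\xi_\pm^jV_p^j\Big(\sum_{(\fa,p\fl)=1}\Psi(\fa)(1+T\chi_\fl(\fa))q^{\N\fa}\pm Th(1-\Psi(\fl)V_\ell)A_\Psi\Big).
\]
Here we used (\ref{trace}), and the fact that $\rho_\kappa$ and $\rho$ have the same Euler factor at $\ell$. Averaging over the two signs gives (\ref{sum}), and the terms with $j=0$ give (\ref{difference}).

Finally, $\langle c\rangle$ multiplies $f^\flat$ by $c\cdot\det\rho_f(\rec c)^{-1}$. The corresponding quantity for $\rho^\pm$ is $c(1+Th\log c)$, which proves (\ref{weight}).
\end{proof}

\subsection{Expansions at the other cusps}

Let $d$ be a positive rational $\Sigma$-unit.

\begin{lemma}\label{whittaker}
Fix $\gamma\in\cK$ trivial outside $\Sigma$, and a rational $p$-adic unit $r>0$. There are a complex polynomial $P$ and a tuple $w$, whose entries lie in Weil groups at primes of $\Sigma$ or primes dividing the numerator of $r$, such that
\[
a_r\big((V_df^\flat)|\gamma\big)=P(\tr\rho_f(w))
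\]
for all $f$ as above, provided $r$ is a unit at $\ell$. They are independent of $f$, $N$, $\ell$, and $\iota$.
\end{lemma}

\begin{proof}
Twist the automorphic representation $\bigotimes\pi_v$ of $f$ by a power of $|\det|$, so that Fourier coefficients are products of local Whittaker functions at $\diag(r,1)$. The coefficient in question is then
\[
a_n(f)\prod_{v\in\Sigma}W_v\big(\diag(r,1)\gamma_v^{-1}\diag(d^{-1},1)\big).
\]
Here $n$ is the prime-to-$\Sigma$ part of $r$, and the Kirillov function of $W_v$ is the characteristic function of $\Z_v^\times$. The factor $a_n(f)$ is zero unless $n\in\Z$, and is a universal polynomial in traces of powers of Frobenius at the primes dividing $n$.

By \cite{Carayol}, the semisimple Weil parameter of $\pi_v$ is that of $\rho_f$, up to a normalization that does not depend on $f$ or its weight. It remains to show that, for fixed $g$, the value $W_v(g)$ is a polynomial in traces of this parameter.

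By the Bruhat decomposition and the local functional equation \cite[\S2]{JL}, $W_v(g)$ is a value of the central character times either a constant or a fixed linear combination of Laurent coefficients of gamma factors of finitely many twists of $\pi_v$. These gamma factors depend only on the semisimple parameter.

As the conductor is bounded, only finitely many restrictions to inertia occur, and traces on inertia separate them. Fix one. If the parameter is a sum of two characters, Tate's formulas show that the coefficients are Laurent polynomials in their two values at Frobenius, symmetric if the characters agree on inertia. If the parameter is the unramified twist of a fixed irreducible representation by $y\in\C^\times$, they are Laurent polynomials in $y$, even if the twist by $-1$ preserves the isomorphism class.

In each case such functions are polynomials in traces. Determinants are polynomials in traces, and characters that differ on inertia are separated by averaging over inertia. An irreducible representation not preserved by the twist by $-1$ has nonzero trace at some element of odd degree.
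\end{proof}

\begin{proposition}\label{cusps}
The series $V_dA_\Psi$ lies in $\V(M)$ for some $M$ supported on $\Sigma$. For every rational $p$-adic unit $r>0$,
\[
a_r\big((V_dA_\Psi)|\gamma\big)=\log_\iota u_{\Psi,\gamma}(r),
\]
where $u_{\Psi,\gamma}(r)$ is a linear combination of the $u_\fQ$, with $\fQ$ above nonsplit primes that lie in $\Sigma$ or divide the numerator of $r$. The element $u_{\Psi,\gamma}(r)$ depends on $\gamma$ only modulo $M$. Neither it nor $M$ depends on $\iota$.
\end{proposition}

\begin{proof}
Add the congruences (\ref{difference}) for $\fl$ and $\fl'$. As $\Psi(\fl)+\Psi(\fl')=0$, the series $4hV_dA_\Psi$ is congruent modulo $p^N$ to an element of $\V(M\ell^n)$, with $M$ fixed. Doing this for two different primes $\ell$, and using (V1), shows that it is congruent to an element of $\V(M)$. Letting $N\to\infty$ proves the first claim.

For the second, choose representatives $\gamma$ modulo $M$ that are trivial outside $\Sigma$. Apply $\gamma$ to the same congruence, use Lemma \ref{whittaker} and (\ref{polynomial}), and let $N\to\infty$. The denominator of $P$ is fixed, so the coefficient equals $\sum_i(\partial_iP)(\tr\rho(w))\,\delta(w_i)$. Lemma \ref{delta} puts this in the stated form.
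\end{proof}

\section{A $p$-adic modular form of weight one}

Put $K_\Sigma=\prod_{v\in\Sigma}K\otimes\Q_v$. Let $\cS_\Sigma\subset\cS$ be the space of Schwartz functions on $K_\Sigma$, extended by the characteristic function of the integers at the other primes. It is stable under $\cK$. For $t\in K_\Sigma^\times$, put $\phi_t(x)=\phi(xt'/t)$.

\begin{definition}\label{correction}
A \emph{correction} is a locally constant family
\[
C_\gamma=b_\gamma+\ord(c|\gamma),\qquad\gamma\in\cK,
\]
of $q$-series with coefficients in $\cU$, subject to the following conditions.
\begin{enumerate}[(a)]
\item We have $c\in\cU\otimes\mathcal T$.
\item The exponents in $b_\gamma$ are positive and have odd $p$-adic valuation, and $U_p^eb_\gamma=b_\gamma$ for some even $e>0$.
\item The coefficient $a_r(C_\gamma)$ is a linear combination of numbers in abelian extensions of $K$ unramified at finite primes outside $\Sigma$. These numbers are units away from $p$ and the nonsplit primes that lie in $\Sigma$ or divide the numerator of $r$.
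\end{enumerate}
\end{definition}

\begin{theorem}\label{weight one}
Let $\phi\in\cS_\Sigma$ be fixed by $\epsilon$. There is a correction $C$ such that, for every $\iota$ and every $t\in K_\Sigma^\times$, the system
\[
\G(\phi_t)+\log_\iota\big(\rec(t)^{-1}C\big)
\]
is modular.
\end{theorem}

\begin{proof}
By Lemma \ref{invariance}, the truth of the statement does not depend on $\epsilon$. The functions for which it holds form a $\cK$-stable subspace. By the same lemma this subspace contains $\phi^\eta-\phi$, with $C=0$, for every positive $\Sigma$-unit $\eta\in K$ of norm one.

\begin{lemma}\label{span}
The space $\cS_\Sigma$ is spanned by these differences and by the $\cK$-translates of functions supported in $K_\Sigma^\times$.
\end{lemma}

\begin{proof}
For $v\in\Sigma$, let $\cS_v^0\subset\cS(K_v)$ be the span of the $\SL_2(\Z_v)$-translates of functions supported in $K_v^\times$. By the Iwasawa decomposition it is stable under $\SL_2(\Q_v)$. Upper triangular unipotent matrices act trivially on the quotient $\cS(K_v)/\cS_v^0$, and hence so does all of $\SL_2(\Q_v)$.

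If $v$ is nonsplit, the quotient is detected by evaluation at $0$. This functional is not invariant under Fourier transform, so the quotient vanishes.

If $v$ splits, a partial Fourier transform identifies the Weil representation with the linear action on $\cS(\Q_v^2)$. It follows that the invariant functionals are spanned by the integrals over the two isotropic lines of $K_v$. Given a pure tensor $\phi$, choose $\eta$ of valuations $k$ and $-k$ at the primes above $v$, with $k>0$, that is a unit elsewhere and fixes the other local factors of $\phi$. Then $(\eta-v^k)(\eta-v^{-k})\phi$ is a pure tensor with the same factors away from $v$, and with $v$-factor in $\cS_v^0$. Modulo differences it is a nonzero multiple of $\phi$. Repeat this for each split $v\in\Sigma$.
\end{proof}

We may thus assume that $\phi$ is the characteristic function of $x_0(1+\ff\co_\Sigma)$, with $x_0\in K_\Sigma^\times$, and that $\epsilon$ generates the totally positive units congruent to $1$ modulo $\ff$. Let $\fb$ be the ideal of $x_0$, and put $d=\alpha\N\fb$.

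The map $x\mapsto x\fb^{-1}$ identifies the totally positive elements in the support of $\phi$, modulo $\epsilon^\Z$, with the integral ideals in the class $[x_0]^{-1}$. It identifies the totally negative elements with the integral ideals in $[x_0]^{-1}\nu$. Hence, for any function $\varrho$ on ideals,
\begin{equation}\label{ray}
\theta\big(\phi(x)\varrho(x\fb^{-1})\big)=\sum_{\Psi(\nu)=-1}c_\Psi\sum_\fa\Psi(\fa)\varrho(\fa)q^{d\N\fa},\qquad c_\Psi=\frac{2\Psi(x_0)}{|\Cl|}.
\end{equation}
Using Proposition \ref{cusps}, define
\[
C_\gamma=\sum_\Psi c_\Psi\Big(\sum_{j>0\text{ odd}}\xi^j\sum_ru_{\Psi,\gamma^{(j)}}(r)\,q^{p^jr}-\tfrac12u_\fP\ord\big((V_d\theta_\Psi)|\gamma\big)\Big),
\]
where $\xi$ and $u_\fP$ depend on $\Psi$. This is a correction, independent of $\iota$, and $\log_\iota C_1=\sum c_\Psi V_dB_\Psi$. Replacing $\phi$ by $\phi_t$ leaves $d$ unchanged and multiplies $c_\Psi$ by $\psi(t)^{-1}$. It therefore replaces $C$ by $\rec(t)^{-1}C$. So it suffices to prove that $\G(\phi)+\log_\iota C$ is modular.

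Fix $N$ and a pair of conjugate auxiliary primes. Sums over $\fl$ will run over this pair. Write $\approx$ for congruence modulo $p^{N-N_0}$, where $N_0$ is independent of $N$ and of the pair. Let $\phi_\fl\in\cS$ be the restriction of $\phi$ to the elements prime to $\fl$, and lift $\lambda_\fl$ to an $\co_p$-valued function on $(\co/\fl)^\times$. Consider the system
\[
F_\gamma=\tfrac12\sum_\fl\Big(\theta\big((\phi_\fl|\gamma)\log\big)+\theta\big((\phi_\fl\lambda_\fl)|\gamma\big)\Big)+\log_\iota C_\gamma
\]
and, after lifting $\chi_\fl(\fb)$ to $\co_p$, the linear combination of cusp forms
\[
g=\frac1{2h}\sum_\fl\sum_\Psi c_\Psi V_d\big(g_{\Psi,\fl}+\chi_\fl(\fb)\theta_{\Psi,\fl}\big)\in\V.
\]
We have $\chi_\fl(x\co)=h(\log x+\lambda_\fl(x))$ and $\sum_\fl(1-\Psi(\fl)V_\ell)=2$. Therefore (\ref{sum}) and (\ref{ray}) give $g\approx F_1$.

We claim that $g|\gamma\approx F_\gamma$ for all $\gamma$. Fix $j\ge0$, and restrict $\phi_\fl\cdot(\log+\lambda_\fl)$ to the elements with $\ord_pQ(x)=j$. Modulo $p^N$ this function is locally constant and $\epsilon$-invariant, so it lifts to an $\epsilon$-invariant Schwartz function supported in $\co_p$ at $p$. By (\ref{zwegers}), the theta series of the lift is a cusp form as in (V2), whose translates are given by the Weil representation. By (V3), the system $\log_\iota C_\gamma^{[j]}$ also consists of the translates of an element of $\V$. Hence there is a $g_j\in\V$ with $F_\gamma^{[j]}\approx g_j|\gamma$ for all $\gamma$. Taking $\gamma=1$ gives $g_j\approx g^{[j]}$. Now (V1) and (V3) give $F_\gamma^{[j]}\approx(g|\gamma)^{[j]}$, which proves the claim.

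By (\ref{weight}), the form $g-\frac12\fe\sum_\fl\theta(\phi_\fl)$ has weight one modulo $p^{N-N_0}$. The function $\Phi=\phi_\fl\lambda_\fl$ satisfies $\Phi-\Phi^\epsilon\equiv\log\epsilon\cdot\phi_\fl$ modulo $p^N$. Combining the claim with Lemma \ref{carry}, we find that
\[
\tfrac12\sum_\fl\G(\phi_\fl)+\log_\iota C
\]
is modular modulo $p^{N-N_0}$.

Finally, $\eta=\varpi/\varpi'$ is negative of norm one, and $(\phi-\phi_\fl)^\eta=\phi-\phi_{\fl'}$. Lemma \ref{invariance} gives $\frac12\sum_\fl\G(\phi_\fl)\sim\G(\phi)$. Thus $\G(\phi)+\log_\iota C$ is modular modulo $p^{N-N_0}$ for every $N$, and so is modular.
\end{proof}

\section{Intersection theory on $\HH\times\HH$}\label{s:intersection}

We return to the RM points $\omega$ and $\tau$, and express the finite products $P_m$ in terms of theta series.

\subsection{Coordinates}\label{ss:coordinates}

For $\beta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in M_2(\Q)$, set
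\[
x=(a\omega+b)-(c\omega+d)\tau,\qquad y=\sqrt{d_K}\,\big((a\omega+b)-(c\omega+d)\tau'\big).
\]
This identifies $M_2(\Q)$ with $K\oplus K$, and the Pl\"ucker relation gives
\begin{equation}\label{det}
\det\beta=\alpha\,xx'+\frac\alpha{d_K}\,yy',\qquad\alpha^{-1}=(\omega-\omega')(\tau-\tau').
\end{equation}
This is the decomposition of the reduced norm attached to a pair of quadratic embeddings \cite[Proposition 2.3]{HS}, in the case where the two quadratic algebras are isomorphic. The lattice $M_2(\Z)$ becomes the image $L$ of $\fa_\omega\otimes\fa_\tau$ under $x_1\otimes x_2\mapsto(x_1x_2,\sqrt{d_K}\,x_1x_2')$.

Write $\omega-\omega'=\sqrt{D_\omega}/a_\omega$ with $a_\omega\in\Z$, and similarly for $\tau$. Let $\Sigma$ consist of the primes dividing $D_\omega D_\tau a_\omega a_\tau$, together with enough split primes to generate the narrow class group. Every nonsplit prime of $\Sigma$ divides the integer $D=\sqrt{D_\omega D_\tau}$. In particular $p\notin\Sigma$. For $v\notin\Sigma$ we have $L_v=\co_v\oplus\co_v$.

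An integer $m$ is regular exactly when no vector $(0,y)\in L$ has determinant $m$. As $p$ is inert, this shows that $p^2m$ is regular if $m$ is, and that $m$ is regular if $\ord_p(m)$ is odd.

Let $t\in K_\Sigma^\times$, and write $t\fa_\omega=\lambda_1\fa_{t\omega}$ and $t\fa_\tau=\lambda_2\fa_{t\tau}$ with $\lambda_i$ totally positive. Let $n$ be the norm of the ideal of $t$. Multiply the coordinates attached to $(t\omega,t\tau)$ by the totally positive numbers $\lambda_1\lambda_2/n$ and $\lambda_1\lambda_2'/n$. Then the determinant is again given by (\ref{det}), with the same $\alpha$, and $M_2(\Z)$ becomes
\[
L_t=(t/t',1)L.
\]
In particular, regularity does not depend on $t$.

Let $\epsilon>1$ be the square of a totally positive unit in the multiplier rings of both $\fa_\omega$ and $\fa_\tau$. The group $\Gamma^2$ acts on $M_2(\Q)$ by $(g_1,g_2)\beta=g_2\beta g_1^{-1}$. It contains elements $u_1,u_2\in\Gamma_\omega\times\Gamma_\tau$ that act by $(\epsilon,1)$ and $(1,\epsilon)$. Decomposing $L$ into cosets of the sum of its intersections with the two axes gives
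\begin{equation}\label{tensor}
\mathbf 1_{L_t}=\sum_i\phi_{i,t}\otimes\varphi_i,
\end{equation}
with all factors fixed by $\epsilon$. This tensor is $\cK$-invariant, as $L_t$ is even and unimodular. Put $\vartheta_i=\theta(\varphi_i)$, formed with $\alpha/d_K$ in place of $\alpha$.

The translates of $\varphi_i$ are supported on the second projection $\sqrt{d_K}\,\fa_\omega\fa_\tau'$ of $L$. The ideal $\fa_\omega\co$ has norm $1/a_\omega$, and likewise for $\tau$. Hence the exponents of every $\vartheta_i|\gamma$ lie in $D^{-1}\Z$.

Next we restate the definition of $P_m$. The rational homology of $\Gamma$ vanishes in positive degrees. So the class of $\gamma_\tau\otimes\tau$ in $H_1(\Gamma,\Q[\Gamma\tau])$ lifts uniquely to a class $Z_\tau$ with coefficients in divisors of degree zero. Up to roots of unity, $P_m$ is the pairing of the cocycle $F_m$ with $Z_\tau$, and lies in $\Q\otimes K^\times$.

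This also explains the convergence of (\ref{J def}). There is no nonzero $\Gamma$-invariant modular symbol with values in $\Z$, so the exponents in $F_m$ sum to zero over each coset $\beta\Gamma$. If $\beta\not\equiv0\pmod p$, the set $\beta\Gamma\omega$ lies in a disc of radius $|\det\beta|_p$ about a point of $\mathbb P^1(\Q_p)$. Hence $F_{mp^{2n+2}}/F_{mp^{2n}}$ tends to $1$ on any fixed divisor of degree zero.

\subsection{Interpretation of the finite products}

\begin{proposition}\label{geometric}
For each $t\in K_\Sigma^\times$ there are real numbers $\Lambda_{m,t}$, for $m\ge0$, with the following properties.
\begin{enumerate}[(a)]
\item The function $\sum_m\Lambda_{m,t}q^m+\sum_iR_s(\phi_{i,t})\vartheta_i$ transforms under $\Gamma$ with weight two.
\item There is a $\varkappa\in\Q^\times$, independent of $m$ and $t$, such that for regular $m$
\[
\varkappa\log P_m(t\omega,t\tau)=a_m\Big(\sum_i\theta(\phi_{i,t}\log)\vartheta_i\Big)+\Lambda_{m,t}\log\epsilon .
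\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use the rescaled coordinates above, and drop $t$ from the notation. The numbers $\Lambda_m$ will come from a theta integral over a chain with boundary, as in \cite{FK}.

Identify $X=\HH\times\HH$ with the space of negative planes in $M_2(\R)$. Orthogonal projection of $\beta$ defines a section $\sigma_\beta$ of the tautological plane bundle. For $\det\beta>0$ its zero locus is the graph $D_\beta$ of $\beta$. For any other $\beta\ne0$ it has no zeros. Let $\Upsilon$ be the Mathai--Quillen Thom form of this bundle, suitably scaled. By \cite{KM,Branchereau}, the Kudla--Millson series
\[
\Theta=\sum_{\beta\in M_2(\Z)}\big(\sqrt{\im z}\;\sigma_\beta\big)^*\Upsilon\cdot q^{\det\beta}
\]
is a closed $\Gamma^2$-invariant $2$-form on $X$, and transforms in $z$ with weight two under $\Gamma$.

The product $\{\omega',\omega\}\times\{\tau',\tau\}$ consists of the planes that are sums of a negative line in each summand of $K\oplus K$. It has coordinates $s_1,s_2>0$. Over it the bundle is trivial and flat, with
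\[
\sigma_\beta=(b_{s_1}(x),b_{s_2}(y)),\qquad\big(\sqrt{\im z}\;\sigma_\beta\big)^*\Upsilon=\tfrac14\,dE_{s_1}(x)\wedge dE_{s_2}(y).
\]
We orient the bundle by this trivialization. The configurations for different $t$ are conjugate under $\GL_2^+(\R)^2$, up to positive rescaling of the real coordinates. So the signs denoted $\pm$ below do not depend on $t$.

Consider the chains
\[
W=[s,\epsilon s]\times[s,\epsilon s],\qquad B_1=\{s\}\times[s,\epsilon s],\qquad B_2=[s,\epsilon s]\times\{s\}.
\]
They satisfy $\partial W=(u_1-1)B_1-(u_2-1)B_2$. The chain $B_1$ is a cycle modulo $\Gamma^2$. As $H_1(\Gamma^2,\Q)=0$, there is a finite smooth rational $2$-chain $S$ with $\partial S=-B_1$ modulo $\Gamma^2$.

Write $\int_S\Theta=\sum_mc_m(\im z)q^m$. Stokes' theorem on $[Y_1,Y_2]\times S$, with $\im z$ as first coordinate, gives
\[
c_m(Y_2)-c_m(Y_1)=-\frac14\sum_{\det\beta=m}\int_{[Y_1,Y_2]\times B_1}dE_s(x)\wedge dE_{s_2}(y).
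\]
Summing over the orbit $\epsilon^\Z y$ extends the integral in $s_2$ to $(0,\infty)$. The integral $\frac12\int_0^\infty dE_{s_2}(y)$ is $-\sgn(y)$ if $yy'>0$, and is zero otherwise. So the right side is the increment of the $m$-th coefficient of $\sum_iR_s(\phi_i)\vartheta_i$. That coefficient tends to zero at infinity, and therefore
\[
\int_S\Theta=\sum_m\Lambda_mq^m+\sum_iR_s(\phi_i)\vartheta_i,\qquad\Lambda_m=\lim_{Y\to\infty}c_m(Y).
\]
For $m<0$ the sections have no zeros, so $\Lambda_m=0$. This proves (a).

Now let $m$ be regular. Every $\beta\in M(m)$ has $x\ne0$, so $D_\beta$ misses $B_1$ by the transcendence of $s$. Hence $\Lambda_m$ is the intersection number of $S$ with $\sum_{\beta\in M(m)}D_\beta$.

Let $\mathcal E$ be the multiplicative group of rational functions of $\beta$ generated by $K^\times$ and the $\Gamma^2$-translates of the linear form $x$, tensored with $\Q$. It sits in an exact sequence
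\[
0\to\Q\otimes K^\times\to\mathcal E\to\Q[\Gamma\omega]\otimes\Q[\Gamma\tau]\to0.
\]
By regularity, its elements can be evaluated on $M(m)$. Shrink $\Upsilon$ radially to a Thom form $\Upsilon_c$ with small support. The finite sums
\[
I(Y\otimes f)=\sum_{\beta\in M(m)}\Big(\int_Y\sigma_\beta^*\Upsilon_c\Big)\otimes f(\beta),
\]
for $2$-chains $Y$ on $X$ and $f\in\mathcal E$, define a map $I:H_2(\Gamma^2,\mathcal E)\to\R\otimes K^\times$. We evaluate it on two classes.

The first is $Z=W\otimes x+S\otimes\epsilon$. It is a cycle because $\partial(W\otimes x)=B_1\otimes\epsilon$. A vector with $y=0$ contributes nothing to the integral over $W$, as its section lies in a flat line subbundle. Any other vector contributes $\sgn(x)\sgn(y)$ if both $x/x'$ and $y/y'$ lie between $s^2$ and $\epsilon^2s^2$, and contributes zero otherwise. Thus $\log_\iota I(Z)$ is the right side of (b).

The second is the image of $Z_\omega\times Z_\tau$ under the map
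\[
\sum_im_i[\omega_i]\otimes\sum_jn_j[\tau_j]\mapsto\prod_{i,j}(\beta\omega_i-\tau_j)^{m_in_j}
\]
from pairs of degree zero divisors to $\mathcal E$. Represent $Z_\omega$ by $\sum c_i\otimes\delta_i$, with paths $c_i$ in general position. The rule
\[
\{r_1,r_2\}\mapsto\sum_{\beta\in M(m)}\sum_i(\beta c_i\cdot\{r_1,r_2\})\,\beta\delta_i
\]
is additive and $\Gamma$-equivariant, for $r_1,r_2$ cusps or generic points of $\HH$. It defines a cohomology class that does not depend on the base point. With a base point in $\HH$, its pairing with $Z_\tau$ is $\pm I(Z_\omega\times Z_\tau)$. Between cusps, the rule depends only on the class of $Z_\omega$ in $H_1(\Gamma,\Q[\Gamma\omega])$. Computing it with the geodesic $\{\omega',\omega\}$ gives twice the divisor of $F_m\{r_1,r_2\}$. Hence $I(Z_\omega\times Z_\tau)=P_m^{\pm2}$.

The images of our two classes in
\[
H_2(\Gamma^2,\Q[\Gamma\omega]\otimes\Q[\Gamma\tau])=H_2(\Gamma_\omega\times\Gamma_\tau,\Q)=\Q
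\]
are proportional. Up to sign, the ratio is the index of $\langle u_1,u_2\rangle$ in $\gamma_\omega^\Z\times\gamma_\tau^\Z$, which depends only on $\epsilon$ and the two multiplier rings. As $H_2(\Gamma^2,\Q)=0$, the classes themselves are proportional with the same ratio. This proves (b).
\end{proof}

\section{Completion of the proofs}

\subsection{A modular form of weight two}

Let $C_{i,\gamma}=b_{i,\gamma}+\ord(c_i|\gamma)$ be the correction attached to $\phi_i$ by Theorem \ref{weight one}. Using the Haar measure of volume one, define $w_m\in\cU$ by
\[
\sum_mw_mq^m=\int_\cK\sum_iC_{i,\gamma}\cdot(\vartheta_i|\gamma)\,d\gamma .
\]
These elements are independent of $\iota$. The next lemma is the reason that the limit (\ref{J def}) involves only finitely many algebraic numbers.

\begin{lemma}\label{periodic}
There is an even $e>0$ such that $w_{p^em}=w_m$ for all integers $m\ge1$.
\end{lemma}

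\begin{proof}
Choose an even $e$ such that $U_p^e$ fixes all $b_{i,\gamma}$ and $\vartheta_i|\gamma$. A term of $b_{i,\gamma}\cdot(\vartheta_i|\gamma)$ with exponent $p^em$ comes from exponents $r+r_1=p^em$ whose valuations have opposite parities. Both are therefore divisible by $p^e$. Dividing by $p^e$ matches these terms with those of exponent $m$.

The remaining contribution to $w_m$ is $2\sum_{j\ge1}\Delta_j(m)$, where
\[
\Delta_j(m)=\int_\cK\sum_i\sum_{p^{2j}\mid r}a_r(c_i|\gamma)\,a_{m-r}(\vartheta_i|\gamma)\,d\gamma .
\]
By (\ref{Up}) and the invariance of the measure, $\Delta_{j+1}(p^2m)=\Delta_j(m)$. The $\Delta_0(m)$ are the coefficients of a cusp form of weight two and level one, and so vanish. Hence this contribution is unchanged by $m\mapsto p^2m$.
\end{proof}

\begin{proposition}\label{weight two}
For every $\iota$ and every $t\in K_\Sigma^\times$, there is a form in $M_2(\Gamma_0(p))$ over $\C_p$ with constant term $\iota(\Lambda_{0,t})\log\epsilon$, whose coefficient at each regular $m$ is
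\[
\varkappa\log J_m(t\omega,t\tau)+\log_\iota\big(\rec(t)^{-1}w_m\big).
\]
\end{proposition}

\begin{proof}
Let $g_i\in\V$ be the weight one form given by Theorem \ref{weight one} for $\phi_i$, $t$, and $\iota$. The form
\[
\mathcal F=\int_\cK\sum_i(g_i\vartheta_i)|\gamma\,d\gamma
\]
has weight two and is fixed by $\cK$. We expand it using (\ref{G def}) and the $\cK$-invariance of (\ref{tensor}).

The first term of (\ref{G def}) contributes $\sum_i\theta(\phi_{i,t}\log)\vartheta_i$. The third contributes a multiple of $\sum_i\theta(\phi_{i,t})\vartheta_i$, which is a cusp form of weight two and level one, and so is zero. The second contributes $\log\epsilon$ times a Laurent series that becomes modular of level one after adding $\sum_iR_s(\phi_{i,t})\vartheta_i$. By Proposition \ref{geometric}(a), this series differs from $\sum\Lambda_{m,t}q^m$ by a weakly holomorphic form of weight two and level one.

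Subtracting $\log\epsilon$ times that form from $\mathcal F$, we see that
\[
\sum_i\theta(\phi_{i,t}\log)\vartheta_i+\log\epsilon\sum_{m\ge0}\Lambda_{m,t}q^m+\sum_m\log_\iota\big(\rec(t)^{-1}w_m\big)q^m
\]
satisfies the hypotheses of (V4). Apply $\lim U_p^{n!}$, and compute the coefficients using Proposition \ref{geometric}(b) and Lemma \ref{periodic}.
\end{proof}

\subsection{The proofs of Theorems \ref{A}, \ref{B}, and \ref{C}}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $\Pi$ consist of $p$ and the nonsplit primes $\ell\le m_0D$. The exponents of $\vartheta_i|\gamma$ lie in $D^{-1}\Z$, so $w_m$ involves only the coefficients $a_r(C_{i,\gamma})$ with $r\in D^{-1}\Z$ and $0<r<m$. By Definition \ref{correction}(c),
\[
w=-\varkappa^{-1}\sum_mn_mw_m\in\C\otimes\cU_0,
\]
where $\cU_0$ is the group of $\Pi$-units in a finite abelian extension $H_0/K$ unramified at finite primes outside $\Sigma$. We may assume $H_\omega H_\tau\subset H_0$.

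The space $M_2(\Gamma_0(p))$ is spanned by the cusp forms and one Eisenstein series with rational coefficients. So on this space the functional $\sum n_ma_m$ is a rational multiple of the constant term. Proposition \ref{weight two} now gives real numbers $y_t$ such that
\begin{equation}\label{all iota}
\log J(t\omega,t\tau)=\log_\iota\big(\rec(t)^{-1}w+y_t\otimes\epsilon\big)
\end{equation}
for every $t\in K_\Sigma^\times$ and \emph{every} $\iota$.

Fix $t$ and $\iota$. Applying (\ref{all iota}) to $\iota\circ\sigma$, for $\sigma\in\mathrm{Aut}(\C)$, shows that $\log_\iota$ is constant on the $\mathrm{Aut}(\C)$-orbit of its argument. It is then constant on the affine span of that orbit in the finite-dimensional space $\C\otimes\cU_0$. This span is stable under $\mathrm{Aut}(\C)$, and so is defined by equations over $\Q$. It is therefore preserved by $\pi\otimes1$, for any $\Q$-linear map $\pi:\C\to\Q$ with $\pi(1)=1$.

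Thus (\ref{all iota}) remains true with $w$ and $y_t$ replaced by $(\pi\otimes1)w\in\Q\otimes\cU_0$ and $\pi(y_t)\in\Q$. The kernel of $\log$ is generated by the roots of unity and the rational powers of $p$. It follows that $J(t\omega,t\tau)$ is algebraic, that a power of it lies in $\cU_0$, and that
\[
J(t\omega,t\tau)\equiv\rec(t)^{-1}J(\omega,\tau)\pmod{\Q\otimes\co[1/p]^\times}.
\]

By our choice of $\Sigma$, every $\sigma\in\mathrm{Gal}(H_0/K)$ has the form $\rec(t)^{-1}$ with $t\in K_\Sigma^\times$. If $\sigma$ fixes $H_\omega H_\tau$, then $t\omega\in\Gamma\omega$ and $t\tau\in\Gamma\tau$. So $\sigma J(\omega,\tau)/J(\omega,\tau)$ lies in $\Q\otimes K^\times$. Its norm to $K$ is trivial, and hence so is the element itself. Therefore $J(\omega,\tau)\in\Q\otimes(H_\omega H_\tau)^\times$.

This proves Theorem \ref{A} and Theorem \ref{B}(b). It also proves Theorem \ref{B}(a), both sides of which depend only on the restriction of $\rec(t)$ to $H_\omega H_\tau$.
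\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The integer $1$ is regular by hypothesis, and $p$ is regular by \S\ref{ss:coordinates}. For the primes in the first list, $S_2(\Gamma_0(p))=0$. For those in the second, $X_0(p)/w_p$ has genus zero, so $U_p=-w_p$ acts trivially on $S_2(\Gamma_0(p))$. Thus $a_1(f)=a_p(f)$ for every cusp form $f$. In both cases Theorem \ref{A} applies.
\end{proof}

\end{document}
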